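\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Meromorphic Function Fields and Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\tiny \tableofcontents }

\begin{abstract}
We prove that the field of meromorphic functions on a connected complex manifold is either finitely generated, of transcendence degree at most the dimension, or has the transcendence degree of the continuum. The first case occurs exactly when every holomorphic line bundle has a finite dimensional space of sections. No compactness, pseudoconcavity or metric hypothesis is made. The same alternative holds for automorphic functions and for first integrals of foliations.
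\end{abstract}

\section{Introduction}\label{intro}

Throughout, $X$ is a connected complex manifold of dimension $n\geq 1$ with countable topology, $\cM(X)$ is its field of meromorphic functions and $\omega_X$ is its canonical bundle. Transcendence degree and finite generation are understood over $\CC$. Meromorphic functions $f_1,\dots,f_r$ are \emph{analytically independent} if $df_1\wedge\dots\wedge df_r\neq 0$. A divisor is a locally finite sum, so it may have infinitely many components. For a field $\CC\subseteq K\subseteq\cM(X)$ and an effective divisor $D$ put
\[
K(D)=\{h\in K^{\times} \mid \dv(h)+D\geq 0\}\cup\{0\}.
\]

When $X$ is compact, the theorem of Thimm and Siegel says that $\cM(X)$ is finitely generated and that analytically dependent functions are algebraically dependent. When $X$ is Stein, $\cM(X)$ has transcendence degree $2^{\aleph_0}$. This leaves two questions about general manifolds. Exactly which of them satisfy the theorem of Thimm and Siegel? And can the theorem fail mildly? For instance, can the meromorphic functions on a surface form the field $\CC(x,y,z)$, or an infinite algebraic extension of $\CC(x,y)$?

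We answer both questions. Theorems \ref{main} and \ref{full} give
\begin{equation}\label{eqn:values}
\trdeg \cM(X)\in\{0,1,\dots,n\}\cup\{2^{\aleph_0}\}.
\end{equation}
The finite values occur if and only if $\dim H^0(X,L)<\infty$ for every holomorphic line bundle $L$, and then the whole theorem of Thimm and Siegel holds on $X$.

The proof rests on a substitute for the extraction of roots. To each effective divisor $D$ we attach a divisor $D'$, \emph{independent of $k$}, such that every non-zero $g\in H^0(X,\cO(kD))$ gives a non-zero $h\in H^0(X,\cO(D'))$ with
\[
\ord_p h>\frac{\ord_p g}{k}-n
\]
at all points $p$ outside a fixed nowhere dense analytic set. We have no way to solve the $\bar\partial$-equation on $X$. So we construct $h$ on the domain of existence of $g$, which is always Stein, and then bound the poles of its pullback to $X$.

\subsection{Relation to earlier work}
For compact manifolds the theorem is due to Thimm \cite{Th} and Siegel \cite{Si}, and for compact spaces to Remmert \cite{Re}. Andreotti and Grauert \cite{AG} extended it to pseudoconcave groups, and Andreotti \cite{An} to pseudoconcave spaces. Families are treated in \cite{AS}, and formal neighborhoods in \cite{Ha} and \cite{HM}. Each of these results deduces the conclusion from a geometric hypothesis. In Siegel's method the hypothesis is used, through the Schwarz lemma, to show that a section of $L^k$ vanishes at a given point to order $O(k)$. Estimates of this kind, for all powers of $L$, also underlie the algebraicity criteria of Bost \cite{Bos} and of Bogomolov and McQuillan \cite{BMc}. Here the estimate is deduced from the finite dimensionality of a single space of sections. The dimension count which then completes the proof is Siegel's. We know of no earlier necessary and sufficient condition, and of no earlier proof of (\ref{eqn:values}).

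Three further ingredients are borrowed. The construction of a holomorphic function from a singular plurisubharmonic weight is due to Bombieri \cite{Bom}, following H\"ormander, and was sharpened by Skoda \cite{Sk}. Waldschmidt \cite{Wa} and Skoda used it with the weight $t\log|P|^2$, for a polynomial $P$ on $\CC^n$, to divide degree and multiplicities by a common factor. Lemma \ref{roots} is their argument on a Riemann domain. Next, the idea of setting an $L^2$ construction against a finite dimensional space of sections appears in work of Napier and Ramachandran \cite{NR} on coverings of complete K\"ahler manifolds. Finally, the continuum of independent functions comes from Mycielski's theorem \cite{My}.

\section{The Analytic Tools}\label{tools}

\subsection{Fields of Invariants}\label{setup}
It costs nothing to treat a class of subfields of $\cM(X)$. Let $\Gamma$ be any set of biholomorphic maps $\gamma:U_\gamma\to V_\gamma$ between open subsets of $X$, and let
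\[
K=\cM(X)^{\Gamma}=\{h\in\cM(X)\mid h\circ\gamma=h \text{ on } U_\gamma \text{ for all }\gamma\in\Gamma\}.
\]
For $\Gamma=\emptyset$ this is $\cM(X)$. The \emph{rank} $r$ of $K$ is the largest number of analytically independent elements of $K$. Thus $r\leq n$, and $K=\CC$ if $r=0$.

Until Corollary \ref{growth} has been proved we assume $r\geq 1$. We fix analytically independent $f_1,\dots,f_r\in K$ and an effective divisor $D$, and write $f=(f_1,\dots,f_r)$. Let $B$ be the union of the support of $D$, the polar sets of the $f_i$, and the set of remaining points where $df_1\wedge\dots\wedge df_r$ vanishes. This is a nowhere dense closed analytic set. Hence $X_0=X\setminus B$ is connected, and
\[
f:X_0\to\CC^r
\]
is a holomorphic submersion.

\subsection{The Riemann Domain of a Function}
Let $R$ be a connected component of the \'etal\'e space of the sheaf $\cO_{\CC^r}$. It is a complex manifold with a locally biholomorphic projection $\pi:R\to\CC^r$. It carries the holomorphic function $G$ which assigns to a germ its value, and it is the unramified domain of existence of $G$. By Oka's theorem, an unramified domain of holomorphy over $\CC^r$ is Stein (\cite{Ok}, see also \cite{Ho}, Section 5.4). So $R$ is a Stein manifold.

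\begin{lemma}\label{domain}
Let $g\in K$ be holomorphic on $X_0$. There are a component $R$ as above and a holomorphic submersion $\lambda:X_0\to R$ such that
\[
\pi\circ\lambda=f,\qquad G\circ\lambda=g .
\]
Moreover $\lambda(\gamma x)=\lambda(x)$ whenever $\gamma\in\Gamma$, $x\in U_\gamma$, and both $x$ and $\gamma x$ lie in $X_0$.
\end{lemma}

{\bf Proof.}
The definition of $r$ gives $dg\wedge df_1\wedge\dots\wedge df_r=0$. Near a point $x\in X_0$ complete $f_1,\dots,f_r$ to a system of coordinates. Then $g$ does not depend on the added coordinates. Hence $g=g_x\circ f$ near $x$ for a unique germ $g_x\in\cO_{\CC^r,f(x)}$.

Put $\lambda(x)=g_x$. Locally $\lambda$ is $f$ followed by a local section of the \'etal\'e space, so it is a holomorphic submersion. As $X_0$ is connected, the image lies in one component $R$. The two identities are clear. Since $f$ and $g$ are invariant, near $x$ we have
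\[
g=g\circ\gamma=g_{\gamma x}\circ f\circ\gamma=g_{\gamma x}\circ f,
\]
and $g_{\gamma x}=g_x$ by uniqueness.

\hfill $\Box$

\subsection{Approximate Powers on a Riemann Domain}
We use H\"ormander's theorem in the following form (\cite{De}, Corollary 5.3). Let $R$ be a Stein manifold of dimension $r$ with a K\"ahler form $\omega$, not necessarily complete. Let $\psi\not\equiv-\infty$ be plurisubharmonic with $i\partial\bar\partial\psi\geq\varepsilon\omega$ for some $\varepsilon>0$. If $v$ is a $\bar\partial$-closed $(r,1)$-form with $\int_R|v|_\omega^2e^{-\psi}\omega^r<\infty$, then $v=\bar\partial u$ for an $(r,0)$-form $u$ with $\int_R i^{r^2}u\wedge\bar u\,e^{-\psi}<\infty$.

Write $dV$ for the pullback by $\pi$ of the Euclidean volume form.

\begin{lemma}\label{roots}
Let $(R,\pi,G)$ be as above, with $G\neq 0$, and let $t>0$. There is a non-zero $H\in\cO(R)$ such that
\begin{equation}\label{eqn:L2}
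I=\int_R|H|^2\,|G|^{-2t}\,(1+|\pi|^2)^{-r-\frac12}\,dV<\infty .
\end{equation}
It satisfies $\ord_wH>t\ord_wG-r$ at every point $w\in R$.
\end{lemma}

{\bf Proof.}
Choose $q\in R$ with $G(q)\neq0$. Let $\chi$ be a smooth function equal to $1$ near $q$, with compact support in a neighborhood of $q$ on which $\pi$ is injective and $G$ has no zero. Put
\[
\omega=i\partial\bar\partial\log(1+|\pi|^2),
\]
\[
\psi=t\log|G|^2+r\log|\pi-\pi(q)|^2+\tfrac12\log(1+|\pi|^2).
\]
Then $\omega$ is a K\"ahler form and $i\partial\bar\partial\psi\geq\frac12\omega$. The form $v=\bar\partial\chi\wedge d\pi_1\wedge\dots\wedge d\pi_r$ has compact support, and $\psi$ is bounded there. We obtain a function $u_0$ with
\[
\bar\partial u_0=\bar\partial\chi,\qquad \int_R|u_0|^2e^{-\psi}dV<\infty .
\]
So $H=\chi-u_0$ is holomorphic. Near $q$ the function $u_0$ is holomorphic and $e^{-\psi}$ is not integrable. Hence $u_0(q)=0$ and $H(q)=1$. The bound (\ref{eqn:L2}) follows because $|\pi-\pi(q)|^2$ is at most a constant times $1+|\pi|^2$.

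Now let $m=\ord_wG$ and $j=\ord_wH$, and use $\zeta=\pi-\pi(w)$ as coordinates at $w$. Since $|G|\leq C|\zeta|^m$, the function $|H|^2|\zeta|^{-2tm}$ is integrable near $w$. Homogeneous holomorphic polynomials of different degrees are orthogonal on spheres, so the mean of $|H|^2$ over $|\zeta|=\rho$ is at least a positive constant times $\rho^{2j}$. Therefore $\rho^{2j-2tm+2r-1}$ is integrable near $\rho=0$. This says that $j>tm-r$.

\hfill $\Box$

\subsection{Local Sections Near $B$}
The domain $R$ depends on $g$. The next lemma bounds from below the distance of $\lambda(x)$ to the boundary of $R$, in terms of $f$ alone. We write $\mathbb{B}(a,\rho)$ for an open Euclidean ball.

\begin{lemma}\label{sections}
Let $z=(z_1,\dots,z_n)$ be coordinates on $X$, defined on a neighborhood of $\{|z|\leq1\}$, in which $B=\{z_1=0\}$. There are positive integers $b,c$ and a number $0<\eta<\frac12$ with the following property. If $|z|<\eta$ and $\delta=|z_1|\neq0$, then $|f|\leq\delta^{-c}$ on $\mathbb{B}(z,\delta/2)$, and there is a holomorphic map
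\[
\sigma:\mathbb{B}(f(z),\delta^b)\to\mathbb{B}(z,\delta/2)
\]
with $f\circ\sigma=\mathrm{id}$ and $\sigma(f(z))=z$.
\end{lemma}

{\bf Proof.}
Let $J_S$ be the $r\times r$ minors of the Jacobian matrix of $f$, indexed by subsets $S\subseteq\{1,\dots,n\}$. For some $a$ all the functions $z_1^af_i$ and $z_1^aJ_S$ are holomorphic near $0$. The common zeros of the $z_1^aJ_S$ lie in $\{z_1=0\}$. By the analytic Nullstellensatz, the ideal which they generate at $0$ contains a power of $z_1$.

Because $\delta<\frac12$, constants can be absorbed into powers of $\delta$. So for small $\eta$ and large $c$ we have $|f|\leq\delta^{-c}$ on $\mathbb{B}(z,\delta/2)$, and $|J_S(z)|\geq\delta^c$ for some $S$ depending on $z$. Let $F$ be the restriction of $f$ to the $r$-plane through $z$ in the coordinate directions of $S$. Cauchy's inequalities and Cramer's rule give an integer $e\geq1$, independent of $z$, such that
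\[
\|F'(z)^{-1}\|\leq\delta^{-e},\qquad \|F''\|\leq\delta^{-e}\ \text{ within distance }\delta/4\text{ of }z .
\]
Put $\rho=\delta^{2e+2}\leq\delta/4$. Within distance $\rho$ of $z$ we get
\[
\|F'(z)^{-1}F'-\mathrm{id}\|\leq\delta^2\leq\tfrac12 .
\]
By the contraction principle, $F$ maps this ball biholomorphically onto an open set containing $\mathbb{B}(f(z),\frac12\rho\delta^e)$. Take $b=3e+3$ and let $\sigma$ be the inverse of $F$.

\hfill $\Box$

\section{Producing Functions With Zeros of High Order}\label{producing}

\begin{proposition}\label{key}
There is an effective divisor $D'$, supported in $B$ and depending only on $f$ and $D$, with the following property. For every $k\geq1$ and every non-zero $g\in K(kD)$ there is a non-zero $h\in K(D')$ such that
\[
\ord_ph>\frac{\ord_pg}{k}-r\qquad\text{for all }p\in X_0 .
\]
\end{proposition}

{\bf Proof.}
Let $Y$ be an irreducible component of $B$ of codimension one, and let $d\geq0$ be its multiplicity in $D$. Fix a point $y$ of the connected manifold $Y^{\circ}=Y\setminus\mathrm{Sing}(B)$, and coordinates centered at $y$ as in Lemma \ref{sections}. With the integers $b,c$ of that lemma put
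\[
N_Y=rb+d+(r+1)c,\qquad D'=\sum_YN_Y\,Y .
\]
The sum is locally finite, and it involves neither $k$ nor $g$.

Given $g$, take $R$ and $\lambda$ from Lemma \ref{domain}, and $H$ from Lemma \ref{roots} with $t=1/k$. Put $h=H\circ\lambda\in\cO(X_0)$. Pullback by a submersion preserves orders of vanishing. So $h\neq0$ and the asserted inequality holds. We must show that $h\in K(D')$.

Work in the chosen coordinates at $y$. Let $|z|<\eta$ and $\delta=|z_1|\neq0$, and let $\sigma$ be the section over $\beta=\mathbb{B}(f(z),\delta^b)$ from Lemma \ref{sections}. Its image lies in $X_0$. The map $\lambda\circ\sigma:\beta\to R$ is a section of $\pi$, so it is injective and preserves volume. The mean value inequality for $H\circ\lambda\circ\sigma$ and (\ref{eqn:L2}) give
\[
|h(z)|^2\leq C_1\delta^{-2rb}\int_{\lambda\sigma(\beta)}|H|^2dV
\leq C_1\delta^{-2rb}\,I\,\sup_{\mathbb{B}(z,\delta/2)}|g|^{2/k}(1+|f|^2)^{r+1}.
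\]
The function $z_1^{kd}g$ is holomorphic near $\{|z|\leq1\}$. Hence $|g|^{2/k}\leq C_2\delta^{-2d}$ on $\mathbb{B}(z,\delta/2)$. We conclude that
\[
|h(z)|\leq C_3\,|z_1|^{-N_Y}.
\]
The constants may depend on $g$ and $k$, but not on $z$. Thus near $y$ the function $h$ has a pole of order at most $N_Y$ along $Y$.

Around any point of $Y^{\circ}$ we can expand $h$ as a Laurent series in a coordinate defining $Y$. The identity theorem, applied to the coefficients, shows that the set of points near which $h$ has a pole of order at most $N_Y$ is closed in $Y^{\circ}$. It is also open and contains $y$, so it is all of $Y^{\circ}$. Consequently $h$ is a holomorphic section of $\cO(D')$ outside an analytic set of codimension at least two, and it extends to a section on $X$.

Finally, Lemma \ref{domain} gives $h\circ\gamma=h$ on a dense open subset of $U_\gamma$, and hence on $U_\gamma$. So $h\in K(D')$.

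\hfill $\Box$

\begin{corollary}\label{growth}
If $K(D')$ is finite dimensional, then there is a constant $C$ such that $\dim K(kD)\leq Ck^r$ for all $k\geq1$.
\end{corollary}

{\bf Proof.}
Fix $p\in X_0$. Functions with different orders at $p$ are linearly independent, so the orders at $p$ of the non-zero elements of $K(D')$ have a maximum $\mu$. By Proposition \ref{key}, every non-zero $g\in K(kD)$ satisfies $\ord_pg<k(\mu+r)$. Write $g=g_p\circ f$ near $p$, as in Lemma \ref{domain}. The linear map which sends $g$ to the terms of degree less than $k(\mu+r)$ in the Taylor series of $g_p$ is then injective. This series has $r$ variables, so we may take $C=(\mu+r)^r$.

\hfill $\Box$

From now on $D$ is no longer fixed. Mycielski's theorem (\cite{My}, or \cite{Ke}, Theorem 19.1) is the following statement. Let $E$ be a non-empty Polish space without isolated points, and let $A_m\subseteq E^m$ be comeager for each $m\geq1$. Then $E$ contains a Cantor set such that, for every $m$, each $m$-tuple of distinct points of it lies in $A_m$.

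\begin{lemma}\label{continuum}
If $K(D)$ is infinite dimensional, then it contains $2^{\aleph_0}$ algebraically independent elements.
\end{lemma}

{\bf Proof.}
The space $H^0(X,\cO(D))$ is a separable Fr\'echet space, on which evaluation at a point outside the support of $D$ is continuous. Its subspace $E=K(D)$ is defined by equations $h(\gamma x)=h(x)$ between such evaluations. So $E$ is closed, and it is a Polish space without isolated points.

Fix $m,d\geq1$ and a point $p$ outside the support of $D$. Vanishing to a given order at $p$ imposes finitely many linear conditions. Hence we can choose non-zero $u_1,\dots,u_m\in E$ whose orders $o_j$ at $p$ satisfy $o_1\geq1$ and $o_{j+1}>d\,o_j$. The monomials $u^\alpha$ with $|\alpha|\leq d$ then have pairwise different orders at $p$, so they are linearly independent. It follows that there are points $x_i$ outside the support of $D$, as many as there are monomials, such that
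\[
\Delta(h_1,\dots,h_m)=\det\big(h^\alpha(x_i)\big)_{\alpha,i}
\]
does not vanish at $u=(u_1,\dots,u_m)$. The function $\Delta$ is continuous on $E^m$, and it restricts to a non-zero polynomial on each complex line through $u$. So $\{\Delta\neq0\}$ is open and dense. Its elements satisfy no non-zero polynomial of degree at most $d$.

Intersecting over $d$, we see that the algebraically independent $m$-tuples form a comeager subset of $E^m$. Mycielski's theorem finishes the proof.

\hfill $\Box$

\begin{thm}\label{main}
Let $X$ be a connected complex manifold, and let $K=\cM(X)^\Gamma$ be a field of invariants of rank $r$. The following are equivalent.

\quad (i) $\trdeg K<2^{\aleph_0}$.

\quad (ii) $K(D)$ is finite dimensional for every effective divisor $D$.

\quad (iii) For every effective divisor $D$ there is a constant $C$ such that $\dim K(kD)\leq Ck^r$ for all $k\geq1$.

\quad (iv) $K$ is finitely generated and $\trdeg K=r$.

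If these conditions hold, analytically dependent elements of $K$ are algebraically dependent. If they fail, $\trdeg K=2^{\aleph_0}$.
\end{thm}

{\bf Proof.}
For $r=0$ we have $K=\CC$ and there is nothing to prove. Let $r\geq1$. Lemma \ref{continuum} shows that (i) implies (ii), and Corollary \ref{growth} that (ii) implies (iii). Clearly (iv) implies (i).

Assume (iii). Choose analytically independent $f_1,\dots,f_r\in K$. They are algebraically independent. Given $g\in K$, choose $D$ such that $K(D)$ contains $f_1,\dots,f_r$ and $g$. The monomials of degree at most $k$ in these $r+1$ functions lie in $K(kD)$. There are $\binom{k+r+1}{r+1}$ of them, which exceeds $Ck^r$ for large $k$. So $g$ is algebraic over $\CC(f)$.

We next bound its degree $m$. Fix $D_0$ with $f_1,\dots,f_r\in K(D_0)$, and let $C_0$ be the constant in (iii) for $D_0$. These do not depend on $g$. After multiplying $g$ by a non-zero element of $\CC[f]$ we may assume that
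\[
g^m+a_1(f)g^{m-1}+\dots+a_m(f)=0,
\]
where the $a_j$ are polynomials. Choose $e\geq1$ with $\deg a_j\leq je$ for all $j$. Suppose that along some irreducible hypersurface the order of the pole of $g$ exceeded the multiplicity of $eD_0$. Then $g^m$ would have a pole there of strictly higher order than all the other terms, which is impossible. Hence $g\in K(eD_0)$. The functions $f^\alpha g^j$ with $|\alpha|\leq k$ and $0\leq j<m$ are linearly independent and lie in $K((k+me)D_0)$. Therefore
\[
m\binom{k+r}{r}\leq C_0(k+me)^r .
\]
Letting $k\to\infty$ gives $m\leq r!\,C_0$. By the primitive element theorem, $K$ is a finite extension of $\CC(f)$. This proves (iv).

Under (iv), any algebraically independent family in $K$ extends to a transcendence basis $g_1,\dots,g_r$. Each $f_i$ is algebraic over this basis, so each $df_i$ is a $K$-linear combination of the $dg_j$. Hence $dg_1\wedge\dots\wedge dg_r\neq0$, and the family is analytically independent.

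Finally, $K$ embeds in the fraction field of a local ring $\cO_{X,p}$. That field has cardinality $2^{\aleph_0}$, so always $\trdeg K\leq2^{\aleph_0}$.

\hfill $\Box$

\section{Applications and Examples}

\subsection{The Field of All Meromorphic Functions}
The case $\Gamma=\emptyset$ answers the two questions of section \ref{intro}.

\begin{thm}\label{full}
For a connected complex manifold $X$ of dimension $n$, exactly one of the following holds.

\quad (a) The field $\cM(X)$ is finitely generated of transcendence degree $r\leq n$, and analytic dependence implies algebraic dependence. Every holomorphic vector bundle on $X$ has a finite dimensional space of sections, and $h^0(X,L^k)=O(k^r)$ for every line bundle $L$.

\quad (b) The field $\cM(X)$ has transcendence degree $2^{\aleph_0}$, and some holomorphic line bundle on $X$ has an infinite dimensional space of sections.
\end{thm}

{\bf Proof.}
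If the conditions of Theorem \ref{main} fail for $K=\cM(X)$, we are in case (b). Suppose that they hold. Only the last sentence of (a) remains to be checked.

Let $E$ be a vector bundle with a non-zero section. Choose a maximal family of sections with $w=s_1\wedge\dots\wedge s_m\neq0$, and let $D$ be the divisorial part of the zero scheme of $w$. Every section $s$ can be written uniquely as $\sum h_is_i$ with $h_i\in\cM(X)$. Here $h_iw$ is the holomorphic section obtained from $w$ by replacing $s_i$ with $s$, so $h_i\in K(D)$. Thus $H^0(X,E)$ embeds in $K(D)^m$.

For the growth estimate we may assume that $L^a\cong\cO(D)$ for some $a\geq1$ and some effective $D$. Consider a residue class modulo $a$ containing an integer $j\geq1$ for which $L^j$ has a non-zero section $s$. For $k$ in this class, multiplication by $s^{a-1}$ embeds $H^0(X,L^k)$ in $K(k'D)$, where $k'=(k+(a-1)j)/a$. Now apply Theorem \ref{main} (iii). The other residue classes contribute no sections.

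\hfill $\Box$

\begin{corollary}\label{spaces}
Let $Z$ be a reduced and irreducible complex space of dimension $n$ with countable topology. Then $\cM(Z)$ is finitely generated of transcendence degree at most $n$, or it has transcendence degree $2^{\aleph_0}$.
\end{corollary}

{\bf Proof.}
Let $X$ be the regular locus of the normalization of $Z$. It is a connected manifold. Normalization does not change the field of meromorphic functions, and on a normal space meromorphic functions extend across the singular set (\cite{GR}, Chapters 8 and 9). So $\cM(Z)=\cM(X)$.

\hfill $\Box$

\begin{ex}
No connected complex surface has $\cM(X)\cong\CC(x,y,z)$ as a $\CC$-algebra. In no dimension is $\cM(X)$ a rational function field in countably infinitely many variables, or an infinite algebraic extension of a finitely generated field.
\end{ex}

\subsection{Automorphic Functions and First Integrals}

\begin{corollary}\label{invariants}
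Each of the following fields is finitely generated of transcendence degree at most $n$, or has transcendence degree $2^{\aleph_0}$:

\quad (i) the meromorphic functions invariant under an arbitrary group of biholomorphisms of $X$;

\quad (ii) the meromorphic first integrals of a holomorphic foliation of $X$, possibly with singularities.
\end{corollary}

{\bf Proof.}
Apply Theorem \ref{main}. In (i) take for $\Gamma$ the group itself. In (ii) take the local flows of the holomorphic vector fields tangent to the regular part of the foliation.

\hfill $\Box$

\begin{remark}
The action in (i) need not be proper. The homotheties of $\CC^n$ give $\CC(\PP^{n-1})$, while the integer translations of $\CC$ give $\cM(\CC^{\times})$, of transcendence degree $2^{\aleph_0}$. Theorem \ref{main} is false for arbitrary subfields of $\cM(X)$: the field $\CC(z,e^z)\subset\cM(\CC)$ has rank one and transcendence degree two.
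\end{remark}

\subsection{A Criterion Using One Adjoint Bundle}
When there are $n$ analytically independent functions, an explicit line bundle can replace $\cO(D')$.

\begin{thm}\label{adjoint}
Let $L$ be a holomorphic line bundle on $X$ with sections $s_0,\dots,s_n$ whose ratios $s_1/s_0,\dots,s_n/s_0$ are analytically independent. If
\[
\dim H^0(X,\omega_X\otimes L^{n+1})<\infty,
\]
then there is a constant $C$ such that $h^0(X,L^k)\leq Ck^n$ for all $k\geq1$.
\end{thm}

{\bf Proof.}
Use subsection \ref{setup} with $\Gamma=\emptyset$, $f_i=s_i/s_0$ and $D=\dv(s_0)$. Let $s$ be a non-zero section of $L^k$ and put $g=s/s_0^k$. Take $R$ and $\lambda$ from Lemma \ref{domain}, and $H$ from Lemma \ref{roots} with $t=1/(2k)$. Since $r=n$, the map $\lambda$ is locally biholomorphic. Consider the non-zero section
\[
\tau=(H\circ\lambda)\,df_1\wedge\dots\wedge df_n\otimes s_0^{n+1}
\]
of $\omega_X\otimes L^{n+1}$ over $X_0$. We claim that it extends to $X$.

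Let $W$ be a relatively compact coordinate ball, with $L$ trivialized near its closure. The graph of $f|_{W\cap X_0}$ is a relatively compact semianalytic subset of $X\times\PP^n$. The fibers of such a set over $\PP^n$ have a bounded number of connected components (\cite{BM}, Theorem 3.14). Here the fibers are discrete. So there is a number $\nu$ such that $f$, and hence $\lambda$, takes each value at most $\nu$ times on $W\cap X_0$.

In the trivialization, $s$ and the $s_i$ are bounded functions on $W$. Hence on $W\cap X_0$ we have
\[
|g|^{1/k}(1+|f|^2)^{n+\frac12}\leq C_1|s_0|^{-2n-2}.
\]
The change of variables formula and (\ref{eqn:L2}) now give
\[
\int_{W\cap X_0}|\tau|^2\leq C_2\,\nu I<\infty .
\]
A square integrable holomorphic function extends across a nowhere dense analytic set, and the claim follows.

Fix $p\in X_0$, and let $\mu$ be the largest order at $p$ of a non-zero section of $\omega_X\otimes L^{n+1}$. Lemma \ref{roots} gives
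\[
\mu\geq\ord_p\tau>\frac{\ord_ps}{2k}-n .
\]
So a section of $L^k$ is determined by its terms of degree less than $2k(\mu+n)$ at $p$. We may take $C=(2\mu+2n)^n$.

\hfill $\Box$

\begin{corollary}\label{algebraic}
Let $\varphi:X\to\PP^N$ be a holomorphic map which is an immersion at some point. If $\omega_X\otimes\varphi^*\cO(n+1)$ has a finite dimensional space of sections, then $\varphi(X)$ lies in an algebraic subvariety of dimension $n$.
\end{corollary}

{\bf Proof.}
The Hilbert function of the Zariski closure of $\varphi(X)$ is at most $h^0(X,\varphi^*\cO(k))$. By Theorem \ref{adjoint} this is $O(k^n)$.

\hfill $\Box$

\begin{ex}\label{sharp}
Let $n\geq2$, let $X=\CC\times\PP^{n-1}$, and let $L$ be the pullback of $\cO(1)$. Take for $s_0,\dots,s_{n-1}$ the homogeneous coordinates, and put $s_n=zs_0$, where $z$ is the coordinate of $\CC$. Then $\omega_X\otimes L^{n-1}$ has no non-zero section, while $H^0(X,L)$ is infinite dimensional. So the exponent $n+1$ in Theorem \ref{adjoint} cannot be lowered to $n-1$.
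\end{ex}

\section{Germs Along a Subset}\label{local}

Let $Z$ be a non-empty connected subset of $X$, for instance a compact complex submanifold or a real hypersurface. The germs of meromorphic functions along $Z$ form the field
\[
\cM(Z\subset X)=\varinjlim_{U\supseteq Z}\cM(U),
\]
where $U$ runs over the connected open neighborhoods of $Z$.

\begin{proposition}\label{germs}
The transcendence degree of $\cM(Z\subset X)$ is at most $n$ or equal to $2^{\aleph_0}$. It is at most $n$ if and only if $H^0(U,L)$ is finite dimensional for every connected neighborhood $U$ of $Z$ and every holomorphic line bundle $L$ on $U$.
\end{proposition}

{\bf Proof.}
The restriction maps are injective, so the field is the directed union of the fields $\cM(U)$. It embeds in the field of meromorphic germs at a point of $Z$, so its cardinality is $2^{\aleph_0}$. If some $U$ falls under case (b) of Theorem \ref{full}, the transcendence degree is therefore $2^{\aleph_0}$. Otherwise any $n+1$ germs are defined on a common $U$ which falls under case (a), and they are algebraically dependent.

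\hfill $\Box$

\section{Remaining Questions}
If the field in Proposition \ref{germs} has finite transcendence degree, must it be finitely generated? Our argument only shows that it is a directed union of finitely generated fields. Does the hypothesis of Theorem \ref{adjoint} already force case (a) of Theorem \ref{full}, so that one line bundle decides the alternative? Finally, Example \ref{sharp} leaves open whether Theorem \ref{adjoint} holds with the exponent $n$.

\end{document}
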